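\documentclass{siamart}
\usepackage{amsfonts,amsmath,algorithmic}

\newtheorem{Assumption}{Assumption}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\DeclareMathOperator*{\argmin}{argmin}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bmu}{\boldsymbol{\mu}}

\title{A Proximal Virtual Queue Algorithm with the Optimal Delay Scaling for General Store-and-Forward Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies packet delay in store-and-forward networks with Poisson arrivals, fixed routes of at most $h$ hops, and link loads of at most $1-\eps$. The classical upper and lower bounds are $O(h/\eps)$ and $\Omega(h+1/\eps)$. The gap is closed here up to polylogarithmic factors, and the answer is $\sqrt{h}/\eps+h/\sqrt{\eps}$. An online algorithm delivers every packet within this delay with high probability, in every network. It sets holding times at the sources by a proximal update in the form used by Yu and Neely, and it schedules the links by vector balancing. A matching lower bound holds even for schedules that know all arrivals in advance. For $h\le 1/\eps$, the optimal long-run average delay is also determined, and is $\sqrt{h}/\eps$ up to polylogarithmic factors.
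\end{abstract}

\section{Introduction}\label{sec:intro}
Let $m$ and $h\le m$ be positive integers, and consider a network of $m$ links. Time is divided into slots $[t,t+1)$, $t\in\{0,1,\ldots\}$, and each link can transmit one packet per slot. A packet crosses the links of its route in order, at most one per slot, and may wait in unlimited buffers. A packet that arrives at time $a$ can be transmitted from slot $\lceil a\rceil$ on. Its \emph{delay} is the time from $a$ to the end of its last transmission. We work under two assumptions.

\begin{Assumption}[Routes]\label{as:routes}
Each route $r$ is a sequence of at most $h$ distinct links. The number of routes is arbitrary.
\end{Assumption}

\begin{Assumption}[Arrivals]\label{as:arrivals}
Packets arrive on the routes as independent Poisson processes with known rates $\lambda_r>0$. For some $\eps\in(0,1/2]$, every link $i$ satisfies $\sum_{r\ni i}\lambda_r\le 1-\eps$.
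\end{Assumption}

The problem is to find the smallest delay that can be guaranteed in all such networks, as a joint function of $h$ and $\eps$. A route of $h$ links forces delay $h$, and a single loaded link forces delay $\Omega(1/\eps)$. The standard upper bound is the product $O(h/\eps)$, which pays a full queueing delay at every hop. Throughout, $c$ and $C$ denote positive universal constants, and $\Vert\cdot\Vert$ is the Euclidean norm.

\subsection{New Algorithm}

Suppose we must serve the packets that arrive during $[0,H]$, for an integer $H\ge1$. An infinite horizon is treated in \cref{sec:application}. Let $L_0$ be a sufficiently large universal constant, and define
\begin{align*}
L=\max\{L_0,\lceil\log_2(mH/\eps)\rceil\},\qquad
W=\text{least power of two}\ \ge L^5\Big(\frac{\sqrt h}{\eps}+\frac{h}{\sqrt\eps}\Big).
\end{align*}
Our main result is that all these packets can be delivered within $6W$ slots with high probability, and that no schedule can improve on this by more than a polylogarithmic factor in the worst network.

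The algorithm first holds each packet at its source and then \emph{releases} it into the network. Let $\ell=\lceil\log_2h\rceil+1$. A \emph{counter} is a pair $(i,I)$, where $i$ is a link and $I$ is a dyadic subinterval of $\{1,\ldots,2^{\ell-1}\}$. Let $\bb_r$ be the $0/1$ vector, indexed by counters, whose entry $(i,I)$ is $1$ when link $i$ is hop $k$ of route $r$ for some $k\in I$. Put
\begin{align*}
\beta^2=h\ell,\qquad K=\beta^2L^2,\qquad \gamma=1/W,\qquad \alpha=(1-\gamma)K/2,
\end{align*}
so that $\Vert\bb_r\Vert^2\le\beta^2$. Packets on route $r$ are held for about $W+x_r$ slots, where $x_r$ is a decision variable. Define
\begin{align*}
f(\bx)=\frac{\gamma K}{2}\sum_r\lambda_rx_r^2,\qquad \bg(\bx)=-\sum_r\lambda_rx_r\bb_r.
\end{align*}
Thus $-\bg(\bx)$ is the mean extra load that $\bx$ keeps at the sources. The algorithm extends the arrival processes outside $[0,H]$ with simulated placeholder packets. Let $H'$ be the least multiple of $W$ that exceeds $H+2W$.

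\begin{algorithm}
\caption{}\label{alg:release}
Start with $\bx(-1)=\mathbf{0}$, $\bQ(0)=\mathbf{0}$, and all routes active. In each slot $t\in\{0,\ldots,H'-1\}$:
\begin{itemize}
\item Set the holding variables to
\[
\bx(t)=\argmin_{\bx}\Big\{f(\bx)+\big[\bQ(t)+\bg(\bx(t-1))\big]^T\bg(\bx)+\alpha\sum_r\lambda_r\big(x_r-x_r(t-1)\big)^2\Big\}.
\]
\item Permanently retire every route with $|x_r(t)|>W$ or $|x_r(t)-x_r(t-1)|>1$. On each route that is still active, release the packets with arrival times in
\[
\big(\,t-1-W-x_r(t-1),\ \ t-W-x_r(t)\,\big].
\]
Let $N_r(t)$ be their number.
\item Set $\bQ(t+1)=\bQ(t)+\bxi(t)-\gamma\big[\bQ(t)+\bg(\bx(t-1))\big]$, where
\[
\bxi(t)=\sum_{r\text{ active}}\Big(N_r(t)-\lambda_r\big[1-x_r(t)+x_r(t-1)\big]\Big)\bb_r.
\]
\end{itemize}
\end{algorithm}

The first step separates over routes. The \emph{virtual queue} $\bQ(t)$ records the random excess of traffic that has not yet been absorbed by spare capacity. Retirement is a safeguard, and with high probability it affects no packet. Released packets are grouped into \emph{frames} of $W$ slots and are forwarded by \cref{alg:plan} in \cref{sec:links}.

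\subsection{Greedy Scheduling and Product-Form Bounds}

If every link uses processor sharing, the network has a product-form distribution, and the mean delay on a route is the sum of $1/(1-\rho_i)$ over its link loads $\rho_i$ \cite{Kelly79}. Stamoulis and Tsitsiklis \cite{ST94} used a comparison with this network to prove an $O(h/\eps)$ bound for greedy routing on hypercubes and butterflies. Harchol-Balter and Wolfe \cite{HW95} extended the comparison to Markovian routing. To the best of our knowledge, no earlier policy improves on the order $h/\eps$ in general networks, and no earlier lower bound for all policies exceeds the order $h+1/\eps$. The present bound gains a factor $\min\{\sqrt h,1/\sqrt\eps\}$, apart from logarithms.

The analogous question for one input-queued switch concerns the joint dependence on the load and the number of ports. It was posed in \cite{STZ11} and is studied in \cite{SWZ14,XZ19,AW26}. Route length plays no role in that single-hop problem.

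\subsection{Static Routing and Vector Balancing}

Leighton, Maggs and Rao \cite{LMR94} showed that a fixed set of packets can be routed in time $O(\text{congestion}+\text{dilation})$. Dynamic counterparts appear in \cite{SV00,AFHLZ00}. These works do not determine the dependence on a vanishing spare capacity $\eps$. \Cref{alg:plan} borrows from \cite{LMR94} the idea of refining delays on shorter and shorter route segments. It chooses the delays one binary digit at a time, as in \cite{LSV86}, using Banaszczyk's theorem \cite{Ban98}. Prefix discrepancy was applied to flow-time scheduling in \cite{BRS22}.

\subsection{The Algorithm of Yu and Neely}

The first step of \cref{alg:release} has the form of the primal update of Yu and Neely \cite{YN17}, written in a weighted norm. They add the previous constraint value to the virtual queue weights and include a proximal term. The quadratic term in the Lyapunov drift then cancels, which gives bounds that do not grow with the number of iterations and an $O(1/t)$ rate for convex programs. Our approach differs in three ways:
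\begin{enumerate}
\item The primal variable is a holding time and not a flow rate.
\item The virtual queue is signed, is driven by the arrival noise, and leaks at rate $\gamma$.
\item A similar drift argument is applied to the response to a single disturbance. It bounds the total energy of that response, and hence the variance of the noisy system in \emph{every direction}.
\end{enumerate}
The third point explains the square root. A holding variable is a sum of prices along a route, and the variance bound makes this sum of order $\sqrt h$ times one price. A related balance between noise and linear feedback appears in the self-balancing walk of \cite{ALS21}.

\section{Preliminaries and Basic Analysis}

We first collect three standard facts and then derive the recursion that governs \cref{alg:release}.

\subsection{Preliminaries}

\begin{Lem}[Banaszczyk \cite{Ban98}]\label{lm:ban}
For any vectors $\bv_1,\ldots,\bv_N\in\mathbb{R}^n$ of norm at most $1$, there are signs $\zeta_j\in\{\pm1\}$ with $\Vert\sum_j\zeta_j\bv_j\Vert_\infty\le C\sqrt{\log(2n)}$.
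\end{Lem}

Such signs can be found in randomized polynomial time \cite{BDGL18}.

\begin{Lem}[McDiarmid \cite{McD89}]\label{lm:mcd}
Let $Y$ be a function of $N$ independent random variables that changes by at most $2$ when one of them is changed. For $z>0$, each of the events $Y\ge\E Y+z$ and $Y\le\E Y-z$ has probability at most $e^{-z^2/(2N)}$.
\end{Lem}

\begin{Lem}\label{lm:moment}
If $\E Y^2=s\ge1$ and $\E Y^4\le s+3s^2$, then $\E|Y|\ge\sqrt s/2$.
\end{Lem}
\begin{proof}
H\"older's inequality gives $\E|Y|\ge(\E Y^2)^{3/2}/(\E Y^4)^{1/2}$, and $\E Y^4\le4s^2$.
\end{proof}

\subsection{Properties of the Virtual Queues}

Define $\bu(t)=\bQ(t)+\bg(\bx(t-1))$ and
\[
\bmu=\sum_r\lambda_r\bb_r,\qquad \bM=\sum_r\lambda_r\bb_r\bb_r^T,\qquad \Vert\bv\Vert_M^2=\bv^T\bM\bv.
\]
Let $\mathcal{F}_t$ be generated by the routes and arrival times of the packets released before slot $t$.

\begin{Lem}\label{lm:queue}
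\Cref{alg:release} has the following properties.
\begin{enumerate}
\item $\Vert\bM\bv\Vert^2\le\beta^2\Vert\bv\Vert_M^2$ for all $\bv$.
\item There are price vectors $\bp(t)$ with $x_r(t)=\bb_r^T\bp(t)$. They satisfy $\bp(-1)=\bu(0)=\mathbf{0}$ and, with $\bd(t)=\bp(t)-\bp(t-1)$,
\begin{align}
\bu(t)&=K\bd(t)+\gamma K\bp(t-1),\label{eq:primal}\\
\bu(t+1)&=(1-\gamma)\bu(t)-\bM\bd(t)+\bxi(t).\label{eq:dual}
\end{align}
\item Given $\mathcal{F}_t$, the unreleased parts of the arrival processes are independent Poisson processes with the original rates. The counts $N_r(t)$ of the active routes are conditionally independent Poisson variables with means $\lambda_r[1-\bb_r^T\bd(t)]\le2\lambda_r$.
\end{enumerate}
\end{Lem}

\begin{proof}~
\begin{enumerate}
\item The matrix $\bM$ is positive semidefinite with nonnegative entries. Its row sums are at most $\beta^2\Vert\bmu\Vert_\infty\le\beta^2$. Hence its eigenvalues lie in $[0,\beta^2]$.
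\item Setting the derivative in the first step to zero gives $x_r(t)=(1-\gamma)x_r(t-1)+\bb_r^T\bu(t)/K$. So we may take $\bp(t)=(1-\gamma)\bp(t-1)+\bu(t)/K$, which is \eqref{eq:primal}. Then $\bg(\bx(t))=-\bM\bp(t)$, and the update of $\bQ$ becomes \eqref{eq:dual}.
\item The vector $\bx(t)$ and the set of active routes are $\mathcal{F}_t$-measurable. On each active route, slot $t$ reads the next unread interval of the arrival process, whose length is $1-\bb_r^T\bd(t)\in[0,2]$. The claim follows by induction on $t$ from the independence of Poisson increments.
\end{enumerate}
\end{proof}

\subsection{Properties of the Drift}

Let $\hat\bu,\hat\bp,\hat\bd$ denote the solution of \eqref{eq:primal}--\eqref{eq:dual} with $\bxi\equiv\mathbf{0}$, $\hat\bu(0)=\bv$ and $\hat\bp(-1)=\mathbf{0}$. In the next lemma, as in \cite{YN17}, the proximal term absorbs a quadratic term in the drift.

\begin{Lem}\label{lm:drift}
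For every $\bv$,
\begin{align}
\sum_{t\ge0}\Vert\hat\bd(t)\Vert_M^2\le\frac{\Vert\bv\Vert^2}{K},\quad
\sum_{t\ge0}\Vert\hat\bp(t)\Vert_M^2\le\frac{W^2\Vert\bv\Vert^2}{K},\quad
\sum_{t\ge0}\Vert\hat\bu(t)\Vert_M^2\le4K\Vert\bv\Vert^2.\label{eq:energy}
\end{align}
Moreover, for all $t\ge0$,
\begin{align}
\Vert\hat\bd(t)\Vert\le\frac{2\Vert\bv\Vert}{K},\qquad
\Vert\hat\bp(t)\Vert\le\frac{W\Vert\bv\Vert}{K},\qquad
\Vert\hat\bu(t)\Vert\le\Vert\bv\Vert.\label{eq:pointwise}
\end{align}
\end{Lem}

\begin{proof}
Write $P(t)=\Vert\hat\bp(t)\Vert_M^2$ and $D(t)=\Vert\hat\bd(t)\Vert_M^2$. Then
\begin{align}
2\hat\bp(t-1)^T\bM\hat\bd(t)=P(t)-P(t-1)-D(t).\label{eq:cross}
\end{align}
Squaring \eqref{eq:dual} gives
\begin{align*}
\Vert\hat\bu(t+1)\Vert^2-\Vert\hat\bu(t)\Vert^2
&\overset{(a)}{\le}-2(1-\gamma)\hat\bu(t)^T\bM\hat\bd(t)+\beta^2D(t)\\
&\overset{(b)}{=}-(1-\gamma)\gamma K\big[P(t)-P(t-1)\big]-\big[(1-\gamma)(2-\gamma)K-\beta^2\big]D(t)\\
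&\overset{(c)}{\le}-(1-\gamma)\gamma K\big[P(t)-P(t-1)\big]-KD(t),
\end{align*}
where (a) uses part 1 of \cref{lm:queue}; (b) uses \eqref{eq:primal} and \eqref{eq:cross}; and (c) uses $\gamma\le1/4$ and $K\ge4\beta^2$. Summing over $t$, with $P(-1)=0$, proves $\Vert\hat\bu(t)\Vert\le\Vert\bv\Vert$ and the first bound in \eqref{eq:energy}. The recursion $\hat\bp(t)=(1-\gamma)\hat\bp(t-1)+\hat\bu(t)/K$ then gives the rest of \eqref{eq:pointwise}.

Next let $\hat\bQ(t)=\hat\bu(t)+\bM\hat\bp(t-1)$, so that $\hat\bQ(0)=\bv$ and $\hat\bQ(t+1)=\hat\bQ(t)-\gamma\hat\bu(t)$. Using \eqref{eq:primal} and \eqref{eq:cross} again,
\begin{align*}
\Vert\hat\bQ(t+1)\Vert^2-\Vert\hat\bQ(t)\Vert^2
&=-(2\gamma-\gamma^2)\Vert\hat\bu(t)\Vert^2-2\gamma\hat\bu(t)^T\bM\hat\bp(t-1)\\
&\le-\gamma K\big[P(t)-P(t-1)-D(t)\big]-2\gamma^2KP(t-1).
\end{align*}
Summing gives $2\gamma^2K\sum_tP(t)\le\Vert\bv\Vert^2+\gamma K\sum_tD(t)\le2\Vert\bv\Vert^2$, which is the second bound in \eqref{eq:energy}. The third follows from $\Vert\hat\bu(t)\Vert_M^2\le2K^2D(t)+2\gamma^2K^2P(t-1)$.
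\end{proof}

\section{Delay Analysis of the New Algorithm}

We show that every frame carries almost exactly its mean load, and that such frames can be forwarded with little queueing. We will use the estimates $\ell\le2L$ and $W\le2^{2L}$, which hold because $L\ge L_0$.

\subsection{An Upper Bound of the Fluctuations}

Put $U=\sqrt KL=\beta L^2$.

\begin{Lem}\label{lm:tail}
For every $t$, route $r$ and counter $e$, each of the events
\[
|u_e(t)|>U,\qquad |x_r(t)-x_r(t-1)|>1,\qquad |x_r(t)|>W
\]
has probability at most $2e^{-L^2/32}$.
\end{Lem}

\begin{proof}
Let $V,z>0$. Consider $Z=\sum_{s<t}\bw_s^T\bxi(s)$ for deterministic vectors $\bw_s$ such that
\begin{align}
\sum_s\Vert\bw_s\Vert_M^2\le V,\qquad \beta\max_s\Vert\bw_s\Vert\le 4V/z.\label{eq:conditions}
\end{align}
For $\theta=\pm z/(4V)$ we have $|\theta\bb_r^T\bw_s|\le1$ for all $r$ and $s$. By part 3 of \cref{lm:queue} and the inequality $e^y-1-y\le y^2$ for $|y|\le1$,
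\[
\E\big[e^{\theta\bw_s^T\bxi(s)}\mid\mathcal{F}_s\big]\le\exp\Big(\sum_r2\lambda_r\theta^2(\bb_r^T\bw_s)^2\Big)=e^{2\theta^2\Vert\bw_s\Vert_M^2}.
\]
Hence $\E e^{\theta Z}\le e^{2\theta^2V}$, and $\Pr[|Z|>z]\le2e^{-z^2/(8V)}$.

The system \eqref{eq:primal}--\eqref{eq:dual} is linear. The maps from $\bv$ to $\hat\bu(j)$, $\hat\bd(j)$ and $\hat\bp(j)$ are polynomials in $\bM$, so they are symmetric. Therefore
\[
\bv^T\bu(t)=\sum_{s<t}\hat\bu(t-1-s)^T\bxi(s),
\]
and the same holds for $\bd$ and $\bp$. By \cref{lm:drift}, the conditions \eqref{eq:conditions} hold in each of the following cases:
\begin{itemize}
\item For $u_e(t)$, with $\bv$ the $e$th unit vector, $V=4K$ and $z=U$.
\item For $\bb_r^T\bd(t)$, with $\bv=\bb_r$, $V=1/L^2$ and $z=1$.
\item For $\bb_r^T\bp(t)$, with $\bv=\bb_r$, $V=W^2/L^2$ and $z=W$.
\end{itemize}
In all three cases $z^2/(8V)\ge L^2/32$.
\end{proof}

\subsection{Frame Loads}

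Frame $n$ consists of the slots $nW,\ldots,(n+1)W-1$. For an interval $I$ of hop indices, let $\mu(i,I)$ be the total rate of the routes that use link $i$ at a hop in $I$.

\begin{Lem}\label{lm:frames}
With probability at least $1-e^{-L^2/40}$, both of the following hold.
\begin{enumerate}
\item Every packet that arrives at a time $a\in[0,H]$ is released by slot $\lceil a\rceil+2W$.
\item For every link $i$ and interval $I$, at most $W\mu(i,I)+8\ell U$ of the packets released in any one frame use link $i$ at a hop in $I$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \cref{lm:tail}, a given route is retired with probability at most $\delta=4H'e^{-L^2/32}$. Note that $\sum_r\lambda_r\le m$.

Part 1 holds on every route that is never retired, because there $|x_r(t)|\le W$. When a route is retired, the rest of its arrival process is still Poisson. So the expected number of packets that violate part 1 is at most $mH\delta$.

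Let $\Lambda$ be the total rate of the routes that are ever retired. Suppose that
\begin{align}
\Lambda\le1/(2W)\qquad\text{and}\qquad\Vert\bu(t)\Vert_\infty\le U\ \text{ for all }t\le H'.\label{eq:good}
\end{align}
By Markov's inequality and \cref{lm:tail}, this fails with probability at most $2Wm\delta+8mhH'e^{-L^2/32}$. All the failure probabilities together are at most $2^{CL}e^{-L^2/32}\le e^{-L^2/40}$.

Under \eqref{eq:good}, equation \eqref{eq:primal} gives $\Vert\bp(t)\Vert_\infty\le WU/K$ and $\Vert\bd(t)\Vert_\infty\le2U/K$. Hence $|1-\bb_r^T\bd(t)|\le1+2U/L^2\le2U$ for all $r$. The definition of $\bxi(t)$ and \eqref{eq:dual} give
\[
\sum_{r\text{ active}}N_r(t)\bb_r-\bmu=\bu(t+1)-\bu(t)+\gamma\bu(t)-\sum_{r\text{ retired}}\lambda_r\big[1-\bb_r^T\bd(t)\big]\bb_r.
\]
Sum this over a frame. Every entry of the result has absolute value at most $2U+\gamma WU+2UW\Lambda\le4U$. Part 2 follows because $I$ is a disjoint union of at most $2\ell$ dyadic intervals.
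\end{proof}

\subsection{Link Scheduling}\label{sec:links}

Let $J=\log_2W\le2L$ and $\tau=\lceil L^{7/2}/\sqrt\eps\,\rceil$. For $j\in\{0,\ldots,J-1\}$, put
\[
h_j=\max\big\{\lceil1/\eps\rceil,\lceil2^j/\tau\rceil\big\},\qquad\Delta_j=C_1L^2\sqrt{h_j},
\]
where $C_1$ is a universal constant fixed in \cref{lm:plan}. A \emph{$j$-segment} of a packet is the set of its hops $k$ with a common value of $\lceil k/h_j\rceil$. Define offsets by $\sigma(1)=0$ and
\[
\sigma(k+1)=\sigma(k)+\tau+\sum_{j:\ h_j\text{ divides }k}2^j.
\]
Since $2^j/h_j\le\tau$, we have $\sigma(h)\le(J+1)h\tau\le W$.

\begin{algorithm}
\caption{}\label{alg:plan}
At the end of frame $n$, set $T_J(\pi,k)=(n+1)W+\sigma(k)$ for every hop $k$ of every packet $\pi$ released in that frame. For $j=J-1,\ldots,0$:
\begin{itemize}
\item Give each $j$-segment a sign, and let $\zeta_j(\pi,k)$ be the sign of the segment that contains hop $k$. Choose the signs so that, for all links $i$ and all $t$,
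\[
G_j(i,t)=\sum_{(\pi,k)\text{ on link }i:\ T_{j+1}(\pi,k)\le t}\zeta_j(\pi,k)\qquad\text{satisfies}\qquad|G_j(i,t)|\le\Delta_j.
\]
\item Set $T_j(\pi,k)=T_{j+1}(\pi,k)+2^j$ if $\zeta_j(\pi,k)=1$, and $T_j(\pi,k)=T_{j+1}(\pi,k)$ otherwise.
\end{itemize}
Call $T_0(\pi,k)$ the \emph{planned slot} of the hop. Each link transmits its packets in order of planned slots, as early as possible but never before the planned slot.
\end{algorithm}

\begin{Lem}\label{lm:plan}
For the packets of frame $n$, the following hold.
\begin{enumerate}
\item Every interval $[T_j(\pi,k),T_j(\pi,k)+2^j)$ lies in $[(n+1)W,(n+3)W)$.
\item $T_0(\pi,k+1)\ge T_0(\pi,k)+\tau$.
\item The signs required by \cref{alg:plan} exist if $C_1$ is large enough.
\end{enumerate}
\end{Lem}

\begin{proof}~
\begin{enumerate}
\item For a given hop these intervals are nested, and the claim holds for $j=J$ because $\sigma(k)\le W$.
\item Hops $k$ and $k+1$ have the same sign at level $j$ unless $h_j$ divides $k$. In that case the term $2^j$ in $\sigma(k+1)-\sigma(k)$ covers the difference.
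\item Use one coordinate for each pair of a link and a dyadic subinterval of the $2W$ slots in part 1. There are at most $4mW$ coordinates. Give a $j$-segment the entry $1$ in a coordinate if it has a hop on that link with $T_{j+1}$ in that subinterval. The links of a route are distinct, so this vector has squared norm at most $(J+2)h_j$. Apply \cref{lm:ban}. Each $G_j(i,t)$ is a sum of at most $J+2$ coordinates of the signed sum, so $|G_j(i,t)|\le C(J+2)^{3/2}\sqrt{h_j\log(8mW)}\le\Delta_j$.
\end{enumerate}
\end{proof}

\begin{Lem}\label{lm:burst}
Suppose part 2 of \cref{lm:frames} holds. Then, on every link, any $s$ consecutive slots contain at most $s+\tau-1$ planned hops.
\end{Lem}

\begin{proof}
Fix a link $i$. Let $F_j(t)$ be $2^{-j}$ times the number of hops on link $i$, from all frames, with $T_j\le t<T_j+2^j$. Then $F_0(t)$ counts the hops planned for slot $t$, and $F_0=F_J+\sum_{j<J}(F_j-F_{j+1})$.

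A hop with index $k$ contributes to $F_J(t)$ exactly when its frame is $\lfloor(t-\sigma(k))/W\rfloor-1$. As $k$ varies, this takes at most two values, each on an interval of $k$. Hence
\begin{align}
F_J(t)\le1-\eps+16\ell U/W\le1-\eps/2,\label{eq:flat}
\end{align}
because $\ell U\le CL^{7/2}\sqrt h$ and $W\ge L^5\sqrt h/\eps$.

The contribution of one frame to $F_j(t)-F_{j+1}(t)$ is
\[
E_j(t)=2^{-j-1}\big[-G_j(i,t)+2G_j(i,t-2^j)-G_j(i,t-2^{j+1})\big].
\]
Therefore $|E_j(t)|\le2\Delta_j/2^j$. Summing the formula over $t'\le t$ leaves $2^{j+1}$ values of $G_j$, so also $|\sum_{t'\le t}E_j(t')|\le\Delta_j$. Each hop contributes total mass $1$ to both $F_j$ and $F_{j+1}$. So, by part 1 of \cref{lm:plan}, both quantities vanish outside $[(n+1)W,(n+3)W)$. At any $t$ they are thus nonzero for at most two frames. There are two kinds of levels:
\begin{itemize}
\item If $h_j=\lceil1/\eps\rceil$, then $F_j-F_{j+1}$ sums to at most $4\Delta_j$ over any interval. These levels contribute at most $CL^3/\sqrt\eps\le\tau-1$ in total.
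\item Otherwise $1/\eps<h_j\le2^{j+1}/\tau$. Then $F_j(t)-F_{j+1}(t)\le4\Delta_j/2^j\le8C_1L^2\sqrt\eps/\tau$. These levels contribute at most $CL^3\sqrt\eps/\tau\le\eps/2$ per slot.
\end{itemize}
Adding these contributions to \eqref{eq:flat} proves the lemma.
\end{proof}

\subsection{Delay of the New Algorithm}

\begin{Thm}[Upper Bound]\label{thm:upper}
Under \cref{as:routes,as:arrivals}, with probability at least $1-e^{-L^2/40}$, \cref{alg:release,alg:plan} deliver every packet that arrives in $[0,H]$ with delay at most
\[
6W=O\Big(\Big(\frac{\sqrt h}{\eps}+\frac h{\sqrt\eps}\Big)\log^5\frac{mH}{\eps}\Big).
\]
\end{Thm}

\begin{proof}
Assume the event of \cref{lm:frames}. First suppose that every hop is available at its planned slot. By \cref{lm:burst}, at most $\tau-1$ hops that are due remain at a link at the end of any slot. So a hop planned for slot $t$ is transmitted by slot $t+\tau-1$. By part 2 of \cref{lm:plan}, the packet is then at its next link by the next planned slot. First hops are planned after release. Induction on time shows that every hop is indeed available at its planned slot.

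A packet that arrives at time $a$ is released by slot $\lceil a\rceil+2W$. Its last hop is planned less than $3W$ slots after its release. Its delay is therefore at most $5W+\tau+1\le6W$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

This section shows that each of the two terms in \cref{thm:upper} is necessary. A \emph{schedule} here may depend on all arrivals, including future ones. Packets that arrive outside $[0,H]$ are deleted, which can only help. Let $\eps_0$ be a small universal constant. For $\eps>\eps_0$, both bounds below follow from the trivial bound $h$, so the proofs assume $\eps\le\eps_0$.

The examples can be realized in simple directed graphs. Give each link its own endpoints, and insert a connecting link for each pair of links that are consecutive on some route. This at most doubles $h$, does not raise the maximum load, and can only make scheduling harder.

\subsection{The Cost of Storing Fluctuations}

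\begin{Thm}\label{thm:lower1}
For all $h$ and $\eps$ there is a network with $m=2h$ links with the following property. For $H=\lceil h/\eps^3\rceil$, with probability at least $1/2$, the average delay $D$ of every schedule satisfies
\[
D\ge\frac{c\sqrt h}{\eps\sqrt{\log(h/\eps)}}.
\]
\end{Thm}

\begin{proof}
The network has $h$ layers, each with two parallel links labeled $\pm1$. Packets arrive at total rate $2(1-\eps)$. Packet $\pi$ uses link $s_{\pi,l}$ in layer $l$, where the $s_{\pi,l}$ are independent uniform signs. Let $T=\lfloor(100\eps)^{-2}\rfloor$ and $\kappa=2\ln(3hH)$. Let $A_l(t)$ be the sum of $s_{\pi,l}$ over the arrivals in $(t,t+T]$. With probability at least $1/2$, the following all hold.
\begin{enumerate}
\item The number $N$ of packets lies in $[(2-3\eps)H,3H]$, and at most $4\eps H$ of them arrive after time $H-\eps H$. This follows from Chebyshev's inequality.
\item $\sum_{t=0}^{H-T}\sum_l|A_l(t)|\ge Hh\sqrt T/5$. Indeed, the mean is at least $Hh\sqrt T/4$ by \cref{lm:moment}. Terms at least $T$ apart in time are independent, so the variance is at most $4h^2T^2H$. Chebyshev's inequality bounds the failure probability by $1600T/H\le\eps$.
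\item For every $n\ge1$, every set of $n$ packets, and every choice of a layer $l_\pi$ for each of them,
\begin{align}
\sum_l\Big|\sum_{\pi:\ l_\pi\le l}s_{\pi,l}\Big|\le\sqrt{2nh(h+n\kappa)}\le h\sqrt{2n}+n\sqrt{2h\kappa}.\label{eq:store}
\end{align}
To see this, condition on the arrival times, with $N\le3H$. There are at most $2^h(3hH)^n$ choices of the packets, the layers, and the signs that remove the absolute values. Each gives a sum of at most $nh$ independent signs. By \cref{lm:mcd}, the failure probability is at most $\sum_{n\ge1}(3hH)^{-n}$.
\end{enumerate}

Fix a schedule. We may assume $D\le\eps^2H$, since $\eps^2H\ge h/\eps$. Let $n(t)$ be the number of packets present at time $t$, so that $\sum_{t=1}^Hn(t)\le3HD$. A packet present at time $H$ either arrived after $H-\eps H$ or has delay above $\eps H$. Hence $n(H)\le4\eps H+3D/\eps\le7\eps H$. The number of idle pairs of a link and a slot before time $H$ is therefore at most
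\[
2hH-hN+hn(H)\le10\eps hH.
\]

Let $R_l(t)$ be the sum of $s_{\pi,l}$ over the packets present at time $t$ that have not yet crossed layer $l$. During slots $t,\ldots,t+T-1$, the numbers of transmissions on the two links of layer $l$ differ by $R_l(t)+A_l(t)-R_l(t+T)$. In absolute value this is at most the number of idle slots of those two links. Summing over $l$ and $t$ gives
\[
\frac{Hh\sqrt T}5\le2\sum_{t=1}^H\Vert\bR(t)\Vert_1+10\eps hHT\le2\sum_{t=1}^H\Vert\bR(t)\Vert_1+\frac{Hh\sqrt T}{10}.
\]
Now apply \eqref{eq:store} to $\bR(t)$ and use Jensen's inequality:
\[
h\sqrt T/20\le h\sqrt{6D}+3D\sqrt{2h\kappa}.
\]
Thus $D\ge cT$ or $D\ge c\sqrt{hT/\kappa}$. In the first case, $D\ge h$ gives $D\ge\sqrt{chT}$. Either case proves the theorem.
\end{proof}

\subsection{The Cost of Cross Traffic}

\begin{Thm}\label{thm:lower2}
For $h\ge1/\eps$ there are a network with $m\le h^5$ links and a horizon $H\le h^3$ with the following property. With probability at least $1/2$, every schedule gives some packet a delay of at least $ch/(\sqrt\eps\log h)$.
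\end{Thm}

\begin{proof}
Decreasing $h$ by one if necessary, assume that $h$ is even and $h\ge1/(2\eps)$. In particular, $h$ is large. Let $m=h^5$, $H=h^3$, $c_1=2^{-16}$ and
\[
D=\Big\lfloor\frac{c_1h}{\sqrt\eps\ln h}\Big\rfloor\le\eps H,\qquad S=\lfloor2^{-18}/\eps\rfloor.
\]
We may assume $D\ge h$, since otherwise the trivial bound suffices.

Partition the links into $m/h$ routes of length $h$, called \emph{highways}, each with rate $1-\eps-\sqrt\eps$. In addition, \emph{cross packets} arrive at total rate $\sqrt\eps\,m/h$. Each makes $h$ independent uniform draws of a link, and its route is this sequence with repeated links deleted. All loads are at most $1-\eps$. Pair up hops $2k-1$ and $2k$ on every highway. For a set $V$ of draws, let $X_i(V)$ be the number of them that equal link $i$, and put
\[
Y(V)=\sum_{\text{pairs }(i,i')}|X_i(V)-X_{i'}(V)|.
\]

Call $V$ \emph{admissible} if $mS\le|V|\le3mS$ and, for some integers $0\le t_1<t_2\le H$, it consists of all draws of the cross packets that arrive in $(t_1,t_2-D]$, together with an interval of draws (possibly empty) of each cross packet that arrives in $(t_1-D,t_1]\cup(t_2-D,t_2]$. With probability at least $1/2$, the following all hold.
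\begin{enumerate}
\item In each unit interval of $[0,H]$, the total numbers of highway arrivals and of cross arrivals are within a factor $1\pm\eps$ of their means. This follows from Chernoff's bound, since both means are at least $h^{7/2}/2$.
\item At most $m/24$ draws are deleted. Their expected number is at most $hH/2=h^4/2$.
\item Every admissible set has $Y(V)\ge m\sqrt S/6$. To see this, condition on arrival times that satisfy item 1. The number of admissible sets is then at most
\[
(H+1)^2(h+1)^{8\sqrt\eps\,Dm/h}\le e^{10c_1m}.
\]
For a fixed set $V$, the difference $X_i(V)-X_{i'}(V)$ satisfies \cref{lm:moment} with $s=2|V|/m\ge2S$. Hence $\E Y(V)\ge m\sqrt S/3$. By \cref{lm:mcd}, $\Pr[Y(V)<m\sqrt S/6]\le e^{-m/216}$, and a union bound applies.
\end{enumerate}

Suppose some schedule has all delays at most $D$. The packets that arrive by time $H-D$ are then delivered by time $H$. By items 1 and 2, the first $H$ slots contain at least $\sqrt\eps\,mH/2$ cross transmissions. The number of idle pairs of a link and a slot among them is at most
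\[
mH-(1-\eps)^2m(H-D)+m/24\le4\eps mH.
\]
Cut these slots greedily into consecutive blocks, closing a block as soon as it contains $mS$ cross transmissions. A slot has at most $m$ transmissions, so a closed block has at most $2mS$ cross transmissions. Hence at least $\sqrt\eps H/(8S)$ blocks are closed. One of them, say $[t_1,t_2)$, has at most $32\sqrt\eps\,mS\le m\sqrt S/16$ idle pairs.

Let $V_0$ be the set of draws transmitted in this block. Attach each deleted draw to the last undeleted draw before it in the same packet. Adding the attached draws to $V_0$ gives an admissible set. By items 2 and 3,
\[
Y(V_0)\ge m\sqrt S/6-m/24\ge m\sqrt S/8.
\]

On the other hand, consider a pair $(i,i')$, and let $Z(t)$ be the number of highway packets waiting between these two links at time $t$. In every slot, each link is idle, or carries a cross packet, or carries a packet of its highway. So $|X_i(V_0)-X_{i'}(V_0)|$ is at most $Z(t_1)+Z(t_2)$ plus the number of idle slots of the two links in the block. By item 1, at most $2Dm/h$ highway packets are present at any integer time. Summing over the pairs gives
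\[
m\sqrt S/8\le4Dm/h+m\sqrt S/16.
\]
Thus $D\ge h\sqrt S/64\ge c_1h/\sqrt\eps$, which contradicts the definition of $D$.
\end{proof}

\subsection{The Optimal Delay Scaling}

The term $h/\sqrt\eps$ is the larger of the two exactly when $h\ge1/\eps$. So \cref{thm:upper,thm:lower1,thm:lower2} combine as follows.

\begin{Thm}\label{thm:overall}
Consider all networks that satisfy \cref{as:routes,as:arrivals}, with $m$ and $H$ at most $(2h/\eps)^5$. The smallest delay that can be guaranteed to all packets with probability greater than $1/2$, in every such network, is
\[
\frac{\sqrt h}{\eps}+\frac h{\sqrt\eps}
\]
up to a factor polynomial in $\log(2h/\eps)$. This holds both for online policies and for offline schedules.
\end{Thm}

\section{Application: Long-Run Average Delay}\label{sec:application}

The classical $O(h/\eps)$ bound concerns average delay over an infinite horizon, so we also treat that criterion. The \emph{long-run average delay} is the limit superior, as $t\to\infty$, of the expected total delay of the arrivals in $[0,t]$ divided by their expected number.

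\begin{Cor}\label{cor:average}
Suppose \cref{as:routes,as:arrivals} hold and $\sum_r\lambda_r\ge1/2$. Some online policy has long-run average delay $O\big((\sqrt h/\eps+h/\sqrt\eps)\log^5(m/\eps)\big)$. In the network of \cref{thm:lower1}, every policy has long-run average delay $\Omega\big(\sqrt h/(\eps\sqrt{\log(h/\eps)})\big)$.
\end{Cor}

\begin{proof}
For the lower bound, apply \cref{thm:lower1} to consecutive intervals of length $\lceil h/\eps^3\rceil$. The event in its proof includes that the interval has at least that many packets.

For the upper bound, let $q=\lceil4/\eps\rceil$ and reserve every $q$th slot for a backup queue. Rescale the clock by $(q-1)/q$ so that it counts the other slots. The loads are then at most $1-\eps/2$, and delays change by at most a constant factor. Divide the rescaled time into epochs of length $H$, a multiple of $q-1$ of order $(m/\eps)^8$ with a large constant.

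In each epoch, run a fresh copy of \cref{alg:release,alg:plan} with parameter $\eps/2$, using placeholders instead of the arrivals of the last $6W$ slots. At the end of the epoch, all undelivered packets join the backup queue. That queue serves packets in order and makes one transmission in each reserved slot.

Let $N$ be the number of arrivals in an epoch, let $B$ be the number that join the backup queue, and let $\chi$ indicate that the event of \cref{thm:upper} fails. These triples are independent and identically distributed across epochs. By the Cauchy--Schwarz inequality and \cref{thm:upper}, $H\,\E[N^2\chi]\le1$. Since $B$ is at most $N\chi$ plus the number of arrivals in the last $6W$ slots, $\E B^2=O(m^2W^2)$.

The backup queue receives one batch per epoch, with service time at most $hqB$. By Kingman's bound \cite{Kin62}, a batch waits for earlier batches an expected time of at most
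\[
\frac{\E[(hqB)^2]}{2(H-hq\,\E B)}=O(1).
\]
This waiting time is independent of the size of the batch. So the expected total delay of the arrivals of an epoch is
\[
O\big(W\,\E N+H\,\E[N\chi]+hq\,\E B^2+\E B\big)=O(W\,\E N+H).
\]
The result follows because $\E N\ge H/2$.
\end{proof}

For $h\le1/\eps$, the two bounds in \cref{cor:average} agree up to polylogarithmic factors.

\section{Conclusions}

This paper determines, up to polylogarithmic factors, how the optimal packet delay in store-and-forward networks depends on route length and spare capacity. The answer $\sqrt h/\eps+h/\sqrt\eps$ lies strictly between the classical bounds when $h$ and $1/\eps$ are both large. The upper bound rests on linear feedback, which keeps the fluctuations of the link prices small in every direction.

The result has limits. The algorithm uses the arrival rates, and its planning step is centralized. Its bound contains powers of $\log(m/\eps)$, so it gives no improvement when $h$ is only polylogarithmic in $m$. For $h>1/\eps$ the bound is tight for the maximum delay, but the optimal average delay is only placed between $h+\sqrt h/\eps$ and $h/\sqrt\eps$, up to logarithms.

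\end{document}
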